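\documentclass[12pt,a4paper,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{length}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
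\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On lifting abelian varieties to the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
For every prime $p$ and every $g \geq 3$ we construct an abelian variety of dimension $g$ over $\Fpbar$ that is not the special fibre of any abelian scheme over the Witt vectors. No polarization is fixed in advance. More precisely, all abelian varieties with a given Newton polygon lift to the Witt vectors if and only if the polygon is ordinary, almost ordinary or supersingular. We also prove that, when ramification is allowed, every isogeny of abelian varieties of dimension at most three lifts to characteristic zero, and that over large fields this fails in every higher dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

By a classical theorem of Mumford \cite{Mu} and Norman--Oort \cite{NO}, an abelian variety $A$ over an algebraically closed field $k$ of characteristic $p$ always lifts to characteristic zero. However, the lift they produce lives over a possibly ramified extension of the Witt ring $W = W(k)$. This leaves the question of whether $A$ lifts to an abelian scheme over $W$ itself. The answer is positive when $A$ is ordinary, by the theory of Serre and Tate, and when $A$ has a polarization of degree prime to $p$, by a theorem of Grothendieck (see \cite{Oo1}).

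If a polarization is required to lift along with $A$, then ramification is known to be necessary: Ogus observed that a superspecial abelian surface can carry a polarization that extends to no lift over $W$ (see \cite{Og}, and \cite{No}, where Norman also bounds the ramification needed in general). But such a surface is a product of two elliptic curves, so it lifts as soon as one may change the polarization.

Without a fixed polarization the problem is harder, and to our knowledge it has remained open. Abelian schemes over $W$ are projective, so lifting $A$ amounts to two steps:
\begin{itemize}
\item lifting $A$ to a formal abelian scheme over $W$;
\item extending some ample line bundle on $A$ to this formal scheme.
\end{itemize}
The first step is unobstructed, and in dimension $g$ it has $g^2$ free parameters. A counterexample must therefore obstruct every ample line bundle on every one of these formal lifts.

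The main result of this article, Theorem \ref{Main}, gives such counterexamples and determines the Newton polygons for which they exist: \emph{all abelian varieties over $k$ with Newton polygon $\xi$ lift to $W$ if and only if $\xi$ is ordinary, almost ordinary or supersingular.} Thus abelian surfaces always lift, whereas counterexamples exist for every $p$ and every $g \geq 3$. They are simple and defined over $\Fpbar$, and no nonzero class in their N\'eron--Severi group extends to any formal lift over $W$. The positive statement for supersingular abelian varieties of arbitrary dimension also seems to be new. Its proof uses polarizations whose degree is highly divisible by $p$.

We then turn to isogenies, allowing any amount of ramification. Isogenies of degree prime to $p$ and isogenies of ordinary abelian varieties are well known to lift, and certain isogenies of Jacobians are lifted in \cite{UY}. We prove that \emph{every isogeny lifts to characteristic zero when $g \leq 3$, while for each $g \geq 4$ there are isogenous abelian varieties that have no isogenous lifts} (Theorems \ref{IsogYes} and \ref{IsogNo}). The latter examples need a ground field of large transcendence degree, and we do not know whether they exist over $\Fpbar$.

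Besides the papers above, the closest earlier work is on lifts with complex multiplication. Oort \cite{Oo3} showed that these need not exist, and Chai, Conrad and Oort \cite{CCO} obstructed them using the action of the CM field on the Lie algebra; see also \cite{KLSS} and \cite{LaO} for the supersingular case. Our examples have Lie algebras of the kind studied in \cite{CCO}. The new point is that over $W$ such a Lie algebra rules out all algebraic lifts, whether or not any endomorphism extends to them. The examples are built in Section \ref{Example}. They rest on an exact criterion for a polarization to lift to $W$, which is proved in Section \ref{Deformation} together with the positive results. Isogenies are treated in Section \ref{Isogenies}.

\subsection*{Conventions}

The field $k$ is algebraically closed of characteristic $p > 0$, and $p = 2$ is allowed. We write $\sigma$ for the Frobenius of $W$. An abelian variety \emph{lifts to $W$} if it is the special fibre of an abelian scheme over $W$; formal lifts are always called formal. Duals of abelian schemes and of $p$-divisible groups carry a superscript $t$. A symmetric Newton polygon of dimension $g$ is \emph{ordinary} if its $p$-rank is $g$, \emph{almost ordinary} if its $p$-rank is $g-1$, and \emph{supersingular} if all its slopes are $1/2$. Dieudonn\'e modules are covariant, and a bar over a module or one of its elements denotes reduction modulo $p$. A bilinear form over $W$ is \emph{nondegenerate} if it becomes perfect after inverting $p$.

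\section{Deformation theory}\label{Deformation}

Lifts over $W$ are governed by the Hodge filtration. We recall this, and then solve the problem in semilinear algebra that it leads to.

\subsection{Background}

Let $X$ be a $p$-divisible group over $k$ with Dieudonn\'e module $(M,F,V)$. Put
\begin{equation*}
\Phi = VM/pM = \ker (F : \Mbar \to \Mbar).
\end{equation*}
A \emph{Hodge summand} of $M$ is a direct summand $L$ of the $W$-module $M$ whose image in $\Mbar$ is $\Phi$. The Dieudonn\'e module of $X^t$ is the dual module $M^* = \Hom_W(M,W)$, and the annihilator of a Hodge summand of $M$ is a Hodge summand of $M^*$. We call $X$ \emph{biconnected} if both $X$ and $X^t$ are connected.

\begin{thm}\label{GM}
A lift $\Xc$ of $X$ over $W$ functorially determines a Hodge summand $L(\Xc) \subset M$, and $L(\Xc^t)$ is the annihilator of $L(\Xc)$. The functor $\Xc \mapsto (X, L(\Xc))$ is an equivalence from $p$-divisible groups over $W$ with biconnected special fibre to biconnected $p$-divisible groups over $k$ equipped with a Hodge summand.
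\end{thm}

For the first assertion see \cite{BBM}. For $p > 2$ the second is a case of the theorem of Grothendieck and Messing \cite[Ch.~V]{Me}. For connected groups it holds for $p = 2$ as well, see \cite[Ch.~IV]{Fo} and \cite{Zi}.

Now let $A$ be an abelian variety of dimension $g$, and let $M$ be the Dieudonn\'e module of $A[p^\infty]$. A symmetric isogeny $\lambda : A \to A^t$ induces a nondegenerate alternating form $\psi$ on $M$ such that
\begin{equation}\label{Compat}
\psi(Fx,y) = \psi(x,Vy)^\sigma, \qquad \text{and hence} \qquad \psi(Fx,Fy) = p\,\psi(x,y)^\sigma .
\end{equation}
By the Serre--Tate theorem \cite[1.2.1]{Ka}, formal lifts of abelian varieties and of their homomorphisms are the same as lifts of the associated $p$-divisible groups and their homomorphisms.

If a polarization $\lambda$ extends to a homomorphism $\Ac \to \Ac^t$ on a formal lift $\Ac$, then the pullback of the Poincar\'e bundle along $(1,\lambda)$ is ample on the special fibre, and $\Ac$ is algebraizable by Grothendieck's existence theorem. Conversely, an abelian scheme over a normal noetherian domain has a polarization \cite[XI.1.4]{Ra}. Therefore $A$ lifts to $W$ if and only if some polarization of $A$ extends to some formal lift over $W$.

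\subsection{Polarizations in unramified deformations}

Let $R$ be a subquotient of $\Mbar$ as a module with operators $F$ and $V$. Since $FV = 0$ on $R$, we have $\rk F + \rk V \leq \dim R$. We say that $R$ is \emph{exact} if equality holds, that is, if $\ker F = \im V$ on $R$. In terms of group schemes, this is the condition of being a truncated Barsotti--Tate group of level one. The module $\Mbar$ is exact. By the description in terms of ranks, an extension of exact modules is exact, and a direct sum is exact if and only if its summands are.

For an alternating form $\psi$ on $M$ and $n \in \Zb$, define
\begin{equation*}
M_n = \{ x \in M : \psi(x,M) \subset p^n W \}, \qquad R_n(\psi) = \im (M_n \to \Mbar).
\end{equation*}
We also write $R_n$ or $R_n(\lambda)$. If $\psi$ is nondegenerate, these subspaces decrease from $R_0 = \Mbar$ to $0$. Their formation commutes with orthogonal direct sums. If $\psi$ satisfies \eqref{Compat}, then $M_n$ and $R_n$ are stable under $F$ and $V$.

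\begin{prop}\label{Linear}
Let $M$ be a Dieudonn\'e module, free of rank $2g$ over $W$, with a nondegenerate alternating form $\psi$ satisfying \eqref{Compat}. Then $M$ has an isotropic Hodge summand if and only if every $R_n(\psi)$ is exact.
\end{prop}

The first half of the proof is a form of the strictness property of the filtered modules of Fontaine and Laffaille \cite{FL}. We give a direct argument that works for all $p$.

\begin{proof}
Taking determinants in \eqref{Compat} shows that $\dim \Phi = g$.

\emph{Necessity.} Let $L$ be an isotropic Hodge summand, and let $L' \subset M^*$ be its annihilator. The injective map $f : M \to M^*$, $x \mapsto \psi(x,-)$, commutes with $F$ and $V$ and carries $L$ into $L'$. Moreover $M_n = f^{-1}(p^n M^*)$. Choose decompositions $M = L \oplus T$ and $M^* = L' \oplus T'$. Since $VM = L \oplus pT$, and likewise for $M^*$, we obtain second decompositions
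\begin{equation*}
M = V^{-1}L \oplus FT, \qquad M^* = V^{-1}L' \oplus FT'.
\end{equation*}
Choose bases of $L,T,L',T'$ and transport them by $V^{-1}$ and $F$. As $F = pV^{-1}$, the matrices of $f$ for the two pairs of decompositions are
\begin{equation}\label{TwoMatrices}
\begin{pmatrix} a & b \\ 0 & d \end{pmatrix} \qquad \text{and} \qquad \begin{pmatrix} a & pb \\ 0 & d \end{pmatrix}^{\sigma},
\end{equation}
where $a : L \to L'$ and $d : T \to T'$ are injective, with cokernels $C_a$ and $C_d$ of finite length.

The cokernel of the first matrix is an extension $Q_\eta$ of $C_d$ by $C_a$. Its class $\eta$ is, up to sign, the class of $b$ in
\begin{equation*}
\Ext^1_W(C_d,C_a) = \Hom(T,L') \big/ \big( a \Hom(T,L) + \Hom(T',L')\, d \big).
\end{equation*}
By \eqref{TwoMatrices}, the modules $Q_\eta$ and $Q_{p\eta}$ have the same elementary divisors. Let $\delta_n : C_d[p^n] \to C_a/p^nC_a$ be the connecting map for multiplication by $p^n$ on $Q_\eta$. Then
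\begin{equation*}
\len Q_\eta[p^n] = \len C_a[p^n] + \len C_d[p^n] - \len (\im \delta_n).
\end{equation*}
The same formula holds for $Q_{p\eta}$ with $p\delta_n$ in place of $\delta_n$. Hence $\im \delta_n = p \im \delta_n$, and so $\delta_n = 0$ for all $n$. This means that every element of $C_d$ killed by $p^n$ lifts to an element of $Q_\eta$ killed by $p^n$. As $C_d$ is a direct sum of cyclic modules, it follows that $\eta = 0$.

We can thus write $b = au + vd$. Replacing $T$ by the graph of $-u$ and $T'$ by the graph of $v$, we may assume that $b = 0$. Then
\begin{equation*}
M_n = L_n \oplus d^{-1}(p^nT'), \qquad \text{where } L_n = a^{-1}(p^nL').
\end{equation*}
So the kernel $\Phi \cap R_n$ of $F$ on $R_n$ is the image of $L_n$. For $l \in L_n$ we have $V^{-1}l \in M$ and $f(V^{-1}l) \in p^nV^{-1}L' \subset p^nM^*$. Therefore $l \in VM_n$, and $R_n$ is exact.

\emph{Sufficiency.} Suppose that all $R_n$ are exact. We first check that, for every $n \geq 0$,
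\begin{equation}\label{Star}
x,y \in M_n \ \text{ and } \ \bar x, \bar y \in \Phi \quad \Longrightarrow \quad \psi(x,y) \in p^{n+1}W.
\end{equation}
By exactness we can write $x = Vx' + pz$ and $y = Vy' + pz'$ with $x',y' \in M_n$ and $z,z' \in M$. Then
\begin{equation*}
\psi(x,y) = p\,\psi(x',y')^{\sigma^{-1}} + p\,\psi(Vx',z') + p\,\psi(z,y),
\end{equation*}
and each term lies in $p^{n+1}W$.

We now forget $F$ and $V$, and prove by induction on $g$ that any $g$-dimensional subspace $\Phi \subset \Mbar$ satisfying \eqref{Star} lifts to an isotropic direct summand. Assume $g > 0$. The module $M$ is an orthogonal sum of planes, on each of which $\psi$ is a power of $p$ times a perfect form. Hence $p^{-n}\psi$ induces a perfect alternating form on $R_n/R_{n+1}$. The image of $\Phi \cap R_n$ in this space is isotropic by \eqref{Star}. The dimensions of these images add up to $g$, so each of them has exactly half the dimension of $R_n/R_{n+1}$.

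Let $n$ be maximal with $M_n = M$. Then $R_{n+1} \neq \Mbar$ by Nakayama's lemma, and therefore $\Phi \not\subset R_{n+1}$. Choose $l \in M$ with $\bar l \in \Phi \setminus R_{n+1}$, and then $m \in M$ with $\psi(l,m) = p^n$. All values of $\psi$ are divisible by $p^n$, so there is an orthogonal decomposition $M = (Wl \oplus Wm) \oplus M^\circ$. The coefficient of $m$ in an element $x$ is $p^{-n}\psi(l,x)$, which by \eqref{Star} is divisible by $p$ when $\bar x \in \Phi$. Thus $\Phi = k\bar l \oplus \Phi^\circ$ with $\Phi^\circ \subset M^\circ/pM^\circ$. The pair $(M^\circ,\Phi^\circ)$ again satisfies \eqref{Star}. If $L^\circ$ is an isotropic summand lifting $\Phi^\circ$, then $Wl \oplus L^\circ$ is one lifting $\Phi$.
\end{proof}

We call a symmetric isogeny $\lambda : A \to A^t$ \emph{good} if all $R_n(\lambda)$ are exact.

\begin{thm}\label{Criterion}
A symmetric isogeny $\lambda : A \to A^t$ extends to some formal lift of $A$ over $W$ if and only if it is good. In particular, $A$ lifts to $W$ if and only if it has a good polarization.
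\end{thm}
\begin{proof}
If $\lambda$ extends to a formal lift, then the Hodge summand of that lift is isotropic by Theorem \ref{GM}, and $\lambda$ is good by Proposition \ref{Linear}.

Conversely, write $A[p^\infty] = X^{\mathrm{bi}} \times X^{\mathrm{ord}}$, where $X^{\mathrm{bi}}$ is biconnected and $X^{\mathrm{ord}}$ is the product of an \'etale and a multiplicative group. The corresponding decomposition $M = M^{\mathrm{bi}} \oplus M^{\mathrm{ord}}$ is orthogonal. If $\lambda$ is good, then $M^{\mathrm{bi}}$ has an isotropic Hodge summand by Proposition \ref{Linear}, so $(X^{\mathrm{bi}},\lambda)$ lifts by Theorem \ref{GM}. \'Etale groups and their homomorphisms lift uniquely, and so do multiplicative ones. Hence $(X^{\mathrm{ord}},\lambda)$ lifts too, and the Serre--Tate theorem finishes the proof.
\end{proof}

\begin{rem}\label{Scaling}
We have $R_n(p\lambda) = R_{n-1}(\lambda)$, and multiplying $\lambda$ by an integer prime to $p$ does not change $R_n$. Hence a nonzero multiple of $\lambda$ is good if and only if $\lambda$ is. The simplest polarizations that are not good are those with kernel $\alpha_p \times \alpha_p$, since $F$ and $V$ then both vanish on $R_1 \neq 0$.
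\end{rem}

\subsection{Abelian varieties that lift}

\begin{prop}\label{AlmostOrdinary}
If $A$ is ordinary or almost ordinary, then every polarization of $A$ is good.
\end{prop}
\begin{proof}
The module $M^{\mathrm{bi}}$ has rank $0$ or $2$. So $\psi$ restricts to a multiple of a perfect form on it, and the biconnected part of $R_n$ is either zero or all of $M^{\mathrm{bi}}/pM^{\mathrm{bi}}$. The remaining part of $R_n$ is the sum of a module on which $F$ is bijective and a module on which $V$ is bijective. All of these are exact.
\end{proof}

\begin{prop}\label{Extension}
Let $A' \subset A$ be an abelian subvariety, and put $A'' = A/A'$. If $A'$ and $A''$ lift to $W$, then so does $A$.
\end{prop}

The subvariety $A'$ is not claimed to extend to the lift of $A$.

\begin{proof}
Let $q : A \to A''$ be the quotient map, and let $0 \to M' \to M \to M'' \to 0$ be the exact sequence of Dieudonn\'e modules. Choose good polarizations $\lambda'$ of $A'$ and $\lambda''$ of $A''$. By Poincar\'e reducibility and Remark \ref{Scaling}, we may assume that $\lambda'$ is the restriction of a polarization $\mu$ of $A$. Denote the three forms by $\psi'$, $\psi''$ and $\psi_\mu$, and choose $c \geq 0$ with $R_{c+1}(\psi') = 0$ and $R_{c+1}(\psi'') = 0$. An alternating form congruent to $\psi'$ modulo $p^{c+1}$ has the same subspaces $R_n$ as $\psi'$. Indeed, this is clear for $n \leq c+1$, and the later ones vanish. The same holds for $\psi''$.

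Fix $r \geq 2c+1$ and consider
\begin{equation*}
\lambda = q^*\lambda'' + p^r\mu .
\end{equation*}
This is a polarization, being the sum of a nef class and an ample class. Let $\psi$ be its form. Choose a complement $P$ to the $W$-submodule $M' \subset M$, and identify $P$ with $M''$. Then $\psi|_P \equiv \psi''$ modulo $p^r$, so $R_n(\psi|_P) = R_n(\psi'')$ for all $n$. In particular, the elementary divisors of $\psi|_P$ divide $p^c$.

For $x \in M'$ we have $\psi(x,P) \subset p^rW$. Hence there is a unique $u(x) \in p^{r-c}P$ such that $x + u(x)$ is orthogonal to $P$. We obtain an orthogonal decomposition $M = P \oplus P^\perp$, where $P^\perp$ is the graph of $u$. The submodules $P^\perp$ and $M'$ have the same image in $\Mbar$. For $x,y \in M'$,
\begin{equation*}
\psi(x+u(x),\,y+u(y)) = \psi(x+u(x),\,y) = p^r \big( \psi'(x,y) + \psi_\mu(u(x),y) \big).
\end{equation*}
So $\psi|_{P^\perp}$ is $p^r$ times a form congruent to $\psi'$ modulo $p^{c+1}$.

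It follows that $R_n(\lambda)$ is the preimage of $R_n(\lambda'')$ in $\Mbar$ for $n \leq r$, and that $R_n(\lambda) = R_{n-r}(\lambda')$ for $n > r$. In the first case $R_n(\lambda)$ is an extension of $R_n(\lambda'')$ by $M'/pM'$. In both cases it is exact, so $\lambda$ is good and Theorem \ref{Criterion} applies.
\end{proof}

\begin{thm}\label{Positive}
If every simple isogeny factor of $A$ is ordinary or almost ordinary, then $A$ lifts to $W$. In particular, every supersingular abelian variety lifts to $W$.
\end{thm}
\begin{proof}
The first claim follows by induction on the dimension from Theorem \ref{Criterion} and the two propositions above. A supersingular abelian variety is isogenous to a power of an elliptic curve \cite{Oo2}, and every elliptic curve is ordinary or almost ordinary.
\end{proof}

\section{The example}\label{Example}

Fix a symmetric Newton polygon $\xi$ of dimension $g$ that is not supersingular. We write it as a sum of blocks, indexed by a finite set of labels $v$, of the following two kinds:
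\begin{enumerate}[(I)]
\item slopes $m_v/d_v < 1/2$ and $1 - m_v/d_v$, each with multiplicity $d_v$, where $m_v \geq 0$ and $\gcd(m_v,d_v) = 1$;
\item slope $1/2$ with multiplicity $2d_v$, there being at most one such block.
\end{enumerate}
Thus $\sum d_v = g$. We first choose an isogeny class with few line bundles. The argument is a variant of that of Lenstra and Oort \cite{LO}, in which we keep track of the behaviour at $p$.

\begin{lem}\label{IsogenyClass}
There is a simple abelian variety $B$ over $\Fpbar$ with Newton polygon $\xi$ such that $K = \End(B) \otimes \Qb$ is a CM field of degree $2g$, unramified at $p$. The places of $K$ above $p$ consist of two complex conjugate places of degree $d_v$ for each block of type {\rm(I)}, and one place of degree $2d_v$ for the block of type {\rm(II)}. The summands of the rational Dieudonn\'e module at these places are isoclinic, with the slopes of the corresponding block.
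\end{lem}
\begin{proof}
Choose two distinct primes $\ell, \ell' \neq p$. By weak approximation for the coefficients of a monic polynomial, together with Krasner's lemma, there is a totally real field $K_0$ of degree $g$ in which $\ell$ splits completely and $\ell'$ is inert, and such that $K_0 \otimes \Qb_p$ is the product of unramified extensions $K_{0,v}$ of degrees $d_v$. (The condition at $\ell'$ makes the polynomial irreducible.) Choose a totally negative $\beta \in K_0$ with the following properties. It is a square in $K_{0,v}$ for $v$ of type (I), and a nonsquare whose square root generates an unramified extension for $v$ of type (II). It has valuation $1$ at one place above $\ell$ and valuation $0$ at the others. Put $K = K_0(\sqrt\beta)$.

The field $K$ has no proper CM subfield. Indeed, such a subfield would be $K_0'(\sqrt{\beta'})$ with $\beta' \in K_0' \subsetneq K_0$, and $\beta/\beta'$ would be a square in $K_0$. The number of places above $\ell$ at which $\beta$ has odd valuation would then be divisible by $[K_0:K_0']$, but this number is $1$.

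Assign to the places $w \mid p$ of $K$ the slopes $s_w$ of their blocks, so that $s_w + s_{\bar w} = 1$. Choose $r > 0$ such that all $rs_w$ are integers and $\prod \mathfrak{p}_w^{rs_w}$ is a principal ideal $(\alpha)$. Then $\pi = p^r\alpha/\bar\alpha$ is a Weil $p^{2r}$-number with valuation $2rs_w$ at $w$. Since some $s_w$ differs from $1/2$, no positive power of $\pi$ is real. Hence every positive power of $\pi$ generates $K$.

Now apply Honda--Tate theory \cite{Ta}. The endomorphism algebra of the simple abelian variety attached to $\pi$ is central over $K$, with invariants $s_w[K_w:\Qb_p]$ modulo $\Zb$ at the places above $p$, and $0$ elsewhere. These numbers are integers, so the algebra is $K$ and the dimension is $g$. The same is true over every finite extension of the ground field. The summand of the Dieudonn\'e module at $w$ has slope $1 - s_w$ in the covariant convention, which gives the last assertion.
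\end{proof}

Let $N$ be the rational Dieudonn\'e module of $B$. The characteristic polynomial of $\pi$ on $N$ is its minimal polynomial, and $K$ is unramified at $p$. Hence
\begin{equation*}
N = \bigoplus_{\tau} N_\tau, \qquad \dim N_\tau = 1, \qquad FN_\tau = N_{\sigma\tau},
\end{equation*}
where $\tau$ runs over the embeddings of $K$ into $W(\Fpbar)[1/p]$. The orbits of $\sigma$ on these embeddings correspond to the places above $p$. We write $\bar\tau$ for the composite of $\tau$ with complex conjugation on $K$. A Dieudonn\'e lattice $M \subset N$ that is stable under $\Oc_K$ is a direct sum of lines $M_\tau \subset N_\tau$, and
\begin{equation*}
FM_\tau = p^{\epsilon(\tau)} M_{\sigma\tau} \qquad \text{with } \epsilon(\tau) \in \{0,1\}.
\end{equation*}
The function $\epsilon$ encodes the action of $\Oc_K$ on the Lie algebra, which is the \emph{Lie type} of \cite{CCO}.

\begin{lem}\label{Lattice}
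Suppose that the $p$-rank of $\xi$ is at most $g-2$. Then there are an $\Oc_K$-stable Dieudonn\'e lattice $M \subset N$ and an embedding $\tau_0$ such that $\epsilon(\tau_0) = \epsilon(\bar\tau_0) = 1$.
\end{lem}
\begin{proof}
Choose a lattice in each $N_\tau$, and define integers $\epsilon(\tau)$ by the formula above. Their sum over the orbit belonging to a place $w$ is $[K_w:\Qb_p]$ times the slope at $w$. Multiplying the lattice in $N_\tau$ by $p^{h(\tau)}$ replaces $\epsilon(\tau)$ by $\epsilon(\tau) + h(\tau) - h(\sigma\tau)$. In this way we obtain every integer valued function with the same orbit sums. Those with values in $\{0,1\}$ come from lattices stable under both $F$ and $V$.

By the assumption on the $p$-rank, there is a block of type (I) with $m_v \geq 1$, or a block of type (II) with $d_v \geq 2$. Take $\tau_0$ in an orbit belonging to this block. In the first case $\tau_0$ and $\bar\tau_0$ lie in different orbits, whose sums $m_v$ and $d_v - m_v$ are both at least $1$. In the second case they lie in one orbit, whose sum is $d_v \geq 2$. In either case there is a function with values in $\{0,1\}$ that has the required sums and takes the value $1$ at $\tau_0$ and $\bar\tau_0$.
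\end{proof}

The lattice $M$ of the lemma is the Dieudonn\'e module of an abelian variety over $\Fpbar$ isogenous to $B$. Let $A$ be its base change to $k$, and extend scalars in $M$ accordingly. This does not change the endomorphism algebra.

We can now test all line bundles on $A$ at once. Let $\lambda : A \to A^t$ be any nonzero symmetric homomorphism. It is an isogeny, because $A$ is simple. The Rosati involution of a polarization $\lambda_0$ is complex conjugation on $K$, and $\lambda \in \lambda_0K_0$. So the form of $\lambda$ satisfies $\psi(ax,y) = \psi(x,\bar ay)$ for $a \in K$, where $\bar a$ is the complex conjugate. Consequently $M_\tau$ pairs nontrivially only with $M_{\bar\tau}$. Writing $\psi(M_\tau,M_{\bar\tau}) = p^{e(\tau)}W$, we get
\begin{equation*}
R_n(\lambda) = \bigoplus_{e(\tau) \geq n} \Mbar_\tau .
\end{equation*}
Applying \eqref{Compat} to generators of $M_\tau$ and $M_{\bar\tau}$ gives
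\begin{equation*}
\epsilon(\tau) + \epsilon(\bar\tau) + e(\sigma\tau) = 1 + e(\tau).
\end{equation*}
In particular $e(\sigma\tau_0) = e(\tau_0) - 1$. Take $n = e(\tau_0)$. Then $R_n$ contains $\Mbar_{\tau_0}$, which is killed by $F$ since $\epsilon(\tau_0) = 1$. On the other hand, the $\sigma\tau_0$-component of $R_n$ is zero, and therefore so is the $\tau_0$-component of $VR_n$. Hence $R_n$ is not exact, and $\lambda$ is not good. By Theorem \ref{Criterion}, we obtain the following.

\begin{thm}\label{Negative}
Let $\xi$ be a symmetric Newton polygon of dimension $g$ that has $p$-rank at most $g-2$ and is not supersingular. Then there is a simple abelian variety $A$ over $k$, defined over $\Fpbar$ and with Newton polygon $\xi$, such that every line bundle on every formal lift of $A$ over $W$ restricts to an algebraically trivial line bundle on $A$. In particular, $A$ does not lift to $W$.
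\end{thm}
\begin{proof}
If a line bundle on $A$ extends to a formal lift, then so does the associated symmetric homomorphism $A \to A^t$. By the computation above this homomorphism is zero, which means that the line bundle is algebraically trivial.
\end{proof}

\begin{rem}
It follows by base change that $A$ is not the geometric reduction of an abelian variety over a number field at a prime of good reduction that is unramified over $p$.
\end{rem}

Putting the two directions together, we arrive at the main theorem.

\begin{thm}\label{Main}
Let $\xi$ be a symmetric Newton polygon of dimension $g$. Every abelian variety over $k$ with Newton polygon $\xi$ lifts to $W(k)$ if and only if $\xi$ is ordinary, almost ordinary or supersingular. In particular, every abelian variety of dimension $g$ over $k$ lifts to $W(k)$ if and only if $g \leq 2$.
\end{thm}
\begin{proof}
The first assertion combines Theorem \ref{Criterion}, Proposition \ref{AlmostOrdinary}, and Theorems \ref{Positive} and \ref{Negative}. For $g \leq 2$ there are no polygons other than the three listed. For $g \geq 3$ there is the one with slopes $1/g$ and $1 - 1/g$.
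\end{proof}

\section{Isogenies}\label{Isogenies}

We say that an isogeny $f : A \to B$ over $k$ \emph{lifts to characteristic zero} if there are a domain $\Lambda$ of characteristic zero, a field $k' \supset k$, a homomorphism $\Lambda \to k'$, and an isogeny of abelian schemes over $\Lambda$ whose base change to $k'$ is isomorphic to $f_{k'}$. As before, no polarization is prescribed.

Put $D = g(g+1)/2$. For a large integer $n$ prime to $p$, let $\Ac_{g,d,n}$ be the moduli scheme over $\Zb[1/n]$ of abelian schemes of dimension $g$ with a polarization of degree $d^2$ and a level $n$ structure \cite{GIT}. Let $\Ic \to \Ac_{g,d,n}$ be the projective scheme parametrizing finite locally free subgroups of a fixed order in the universal abelian scheme. In characteristic zero this morphism has finite fibres, so $\dim \Ic_\Qb \leq D$. We need the following three results.
\begin{enumerate}[(a)]
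\item The deformation ring of $A$ is a power series ring over $W$ in $g^2$ variables. The locus to which a given polarization extends is defined by $g(g-1)/2$ equations (Grothendieck and Mumford, see \cite[\S 2]{Oo1}).
\item The locus in $\Ac_{g,d,n} \otimes k$ where the $p$-rank is at most $g-b$ has dimension at most $D - b$ (Norman and Oort \cite{NO}).
\item Let $X$ be a $p$-divisible group over an algebraically closed field, whose simple isogeny factors have slopes $m_j/(m_j+n_j)$ in nondecreasing order, with $\gcd(m_j,n_j) = 1$. The reduced Rapoport--Zink space $\Mc(X)$, which parametrizes $p$-divisible groups with a quasi-isogeny from $X$, is locally of finite type and has dimension
\begin{equation*}
\sum_j \frac{(m_j-1)(n_j-1)}{2} + \sum_{j<j'} m_jn_{j'}
\end{equation*}
(Viehmann \cite[Theorem B]{Vi}).
\end{enumerate}
The positive result follows the dimension counting method of \cite{Mu} and \cite{NO}.

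\begin{thm}\label{IsogYes}
Let $f : A \to B$ be an isogeny of abelian varieties of dimension $g$ and $p$-rank at least $g-3$, and let $\lambda$ be a polarization of $A$. Then $(f,\lambda)$ lifts to a finite extension of $W$. In particular, every isogeny lifts to characteristic zero when $g \leq 3$.
\end{thm}
\begin{proof}
After the choice of a level structure, $(A,\lambda,\ker f)$ defines a point $x$ of $\Ic_W$. The completed local ring at $x$ is the deformation ring of $(A,B,f,\lambda)$.

Let $(P,\mathfrak m)$ be the deformation ring of the pair $(A,B)$, which has dimension $1 + 2g^2$. Let $I \subset P$ be the ideal of the locus to which $f$ extends. For large $j$ put $I_j = I + \mathfrak m^j$ and $I_j' = \mathfrak m I + \mathfrak m^j$, so that $I_j/I_j' = I/\mathfrak m I$ by the Artin--Rees lemma. The obstruction to extending $f$ from $P/I_j$ to $P/I_j'$ lies in $H^1(A,f^*T_B) \otimes I/\mathfrak m I$. (An extension as a morphism can be translated so that it preserves the origin, and is then a homomorphism.) By the definition of $I$, the obstruction remains nonzero after passing to any nonzero quotient of $I/\mathfrak m I$. Hence $I$ is generated by at most $\dim H^1(A,f^*T_B) = g^2$ elements. Together with (a), this shows that the local ring of $\Ic_W$ at $x$ has dimension at least
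\begin{equation*}
1 + 2g^2 - g^2 - \frac{g(g-1)}{2} = 1 + D.
\end{equation*}

Next we bound the special fibre. Let $A_1$ be the abelian variety at a geometric point of $\Ac_{g,d,n} \otimes k$ with $p$-rank $g - b$, where $b \leq 3$. The reduced fibre of $\Ic$ over this point maps to $\Mc(A_1[p^\infty])$, by dividing out the $p$-part of the subgroup, and this map has finite fibres. The slopes $0$ and $1$ contribute nothing to the formula in (c). The formula therefore gives $0$ for $b \leq 1$ and $1$ for $b = 2$. For $b = 3$ it gives $3$ if the remaining slopes are $1/2$, and $1$ if they are $1/3$ and $2/3$. In all cases the fibre has dimension at most $b$. By (b), the open subset of $\Ic_k$ where the $p$-rank is at least $g - 3$ has dimension at most $D$.

It follows that $p$ is not nilpotent in the local ring at $x$. So $x$ lies in the closure of the generic fibre of $\Ic_W$, and is therefore the specialization of a point with values in a finite extension of $W$.
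\end{proof}

For the negative result we compare fields of definition, an idea that Oort used for CM lifts in \cite{Oo3}.

\begin{lem}\label{Transcendence}
Suppose that an isogeny $A \to B$ of abelian varieties of dimension $g$ lifts to characteristic zero. Then there are an algebraically closed field $k' \supset k$ and an algebraically closed subfield $\kappa \subset k'$, of transcendence degree at most $D$ over $\Fb_p$, over which both $A_{k'}$ and $B_{k'}$ are defined.
\end{lem}
\begin{proof}
We may assume that $k'$ is algebraically closed, and that $\Lambda$ is finitely generated over $\Zb[1/n]$. Replacing $\Lambda$ by its normalization in a finite extension of its fraction field, we may also assume that $\Lambda$ is normal and that the lift of $A$ has a level $n$ structure. This lift then has a polarization by \cite[XI.1.4]{Ra}. We obtain a morphism $\Spec \Lambda \to \Ic$ to one of the schemes defined above. Since $\Lambda$ is a domain of characteristic zero, the morphism factors through the closure of $\Ic_\Qb$, whose fibre over $\Fb_p$ has dimension at most $D$. Let $\kappa$ be the algebraic closure in $k'$ of the residue field at the image of $\Spec k'$.
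\end{proof}

\begin{thm}\label{IsogNo}
Let $g \geq 4$, and suppose that $k$ has transcendence degree greater than $g(g+1)/2$ over $\Fb_p$. Then there are isogenous supersingular abelian varieties $A$ and $B$ of dimension $g$ over $k$ such that no isogeny $A \to B$ lifts to characteristic zero.
\end{thm}
\begin{proof}
Let $E$ be a supersingular elliptic curve over $\Fpbar$. By (c), the space $\Mc(E^g[p^\infty])$ contains an irreducible affine variety $S$ of dimension $g(g-1)/2$. Over $S$, a fixed power of $p$ times the universal quasi-isogeny is an isogeny. Its kernel is a finite locally free subgroup $H \subset E^g \times S$, and distinct geometric points $s$ give distinct subgroups $H_s$. Put $A_s = E^g/H_s$.

Let $\kappa \subset k'$ be algebraically closed fields containing $\Fpbar$, and let $s \in S(k')$. We claim that if $A_s$ is defined over $\kappa$, then $s \in S(\kappa)$. Indeed, homomorphisms of abelian varieties do not change under an extension of algebraically closed fields. So the quotient map $E^g \to A_s$ is defined over $\kappa$, and so is its kernel $H_s$. The morphism from $S$ to the Hilbert scheme of $E^g$ given by $H$ is injective on geometric points, and the claim follows.

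As $g \geq 4$, we have $\dim (S \times S) = g(g-1) > D$. By the assumption on $k$, there is a point $(s,t) \in (S \times S)(k)$ whose residue field has transcendence degree $D+1$. The abelian varieties $A = A_s$ and $B = A_t$ are both isogenous to $E^g$. If an isogeny between them lifted to characteristic zero, then by Lemma \ref{Transcendence} and the claim, $(s,t)$ would be defined over a field of transcendence degree at most $D$. This is a contradiction.
\end{proof}

\end{document}
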